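\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}

\newtheorem{innercustomthm}{Theorem}
\newenvironment{customthm}[1]{\renewcommand\theinnercustomthm{#1}\innercustomthm}{\endinnercustomthm}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb C}\newcommand{\QQ}{\mathbb Q}\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\PP}{\mathbb P}\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}\newcommand{\cW}{\mathcal W}\newcommand{\cI}{\mathcal I}
\newcommand{\Mb}{\overline M}\newcommand{\gp}{\mathrm{gp}}\newcommand{\vir}{\mathrm{vir}}
\newcommand{\sM}{\mathsf M}\newcommand{\sH}{\mathsf H}\newcommand{\fB}{\mathfrak B}
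\newcommand{\Log}{\mathsf{Log}}\newcommand{\Hilb}{\mathsf{Hilb}}\newcommand{\DT}{\mathsf{DT}}
\DeclareMathOperator{\spec}{Spec}

\title{Donaldson--Thomas theory of logarithmically smooth threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct Donaldson--Thomas moduli spaces for every projective, logarithmically smooth family of threefolds. The boundary may be singular, cross itself and have monodromy, the base may be any noetherian logarithmic scheme, and the threefolds may be tame orbifolds. The spaces are proper, carry perfect obstruction theories, and are determined up to subdivisions and roots by a universal property. Over the complex numbers, the invariants are unchanged by logarithmic modifications and constant in logarithmically smooth families. For a simple normal crossings pair, the theory contains that of Maulik and Ranganathan.
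\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

A degeneration argument in enumerative geometry is only as flexible as the class of targets on which the invariants are defined. For stable maps, that class contains every projective logarithmically smooth variety \cite{AC,ACMW,Che,GS}.

Sheaf counting has been developed in less generality. Li and Wu treated smooth divisors \cite{LW}. Maulik and Ranganathan constructed the Donaldson--Thomas theory of a smooth projective complex threefold relative to a simple normal crossings divisor whose components have connected intersections \cite[Theorem~A]{MR}, and later that of simple normal crossings degenerations \cite{MR2}. They expect an extension to all logarithmically smooth targets \cite[\S0.7]{MR}, and invariance under logarithmic modifications \cite[Remark~5.2.2]{MR}.

This paper carries out the extension, over an arbitrary base and for orbifolds. The new cases include divisors that cross themselves, toroidal singularities with monodromy, and multi-parameter degenerations such as Mumford's families of abelian threefolds. They also include logarithmically smooth threefolds over a logarithmic point, whether or not they can be smoothed.

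\subsection{Main results}
A \emph{target} is a projective morphism $X\to B$ of noetherian fine and saturated logarithmic schemes. More generally, $X$ may be a tame Deligne--Mumford stack with projective coarse space and a generating vector bundle. No further condition is placed on either logarithmic structure.

An \emph{expansion} of $X$ over $S\to B$ is a logarithmic modification of $X\times_BS$ that is saturated over $S$. We consider closed substacks of expansions that are logarithmically flat over $S$, with fibres of dimension at most one, degree $d$ and Euler characteristic $n$. Contact orders with the boundary are not prescribed. An \emph{alteration} is a composite of logarithmic blowups and root constructions. A \emph{model} is a proper stack with such a family, from which every other family is pulled back, uniquely, after altering its base and refining its expansion. The precise formulation is Definition~\ref{def:model}.

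\begin{customthm}{A}
For every target $X\to B$ and all $d,n$ there is a model $\DT_{d,n}(X/B)$. It is proper over $B$ with finite diagonalizable stabilizers, so it is Deligne--Mumford in characteristic zero. Any two models have a common alteration.

If $X\to B$ is logarithmically smooth of relative dimension three, every model has a perfect obstruction theory relative to Olsson's stack $\Log_B$. Its deformation and obstruction spaces at an ideal sheaf $\cI$ are $\operatorname{Ext}^1(\cI,\cI)_0$ and $\operatorname{Ext}^2(\cI,\cI)_0$.
\end{customthm}

In the next statement, a \emph{point} $b\to B$ is a logarithmic map from $\spec\CC$, equipped with the trivial or the standard logarithmic structure.

\begin{customthm}{B}
Let $B$ be of finite type over $\CC$, and let $X\to B$ be a logarithmically smooth target of relative dimension three. For each point $b$, the models of $X_b$ carry virtual classes with the following properties.
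\begin{enumerate}[(i)]
\item They are identified by pushforward from a common alteration, and do not change when $X$ is replaced by a logarithmic modification.
\item If $B$ is connected and $\gamma\in H^\star(\DT_{d,n}(X/B),\QQ)$, the integral of $\gamma$ over $[\DT_{d,n}(X/B)\times_Bb]^\vir$ is independent of $b$.
\item If $(X|D)$ is a pair as in \cite{MR}, then up to alteration the space $\DT_{\beta,n}(X|D)$ constructed there is open and closed in a model, and the virtual classes agree.
\end{enumerate}
\end{customthm}

\subsection{Coordinates in place of a stability condition}
The construction of \cite{MR} starts from a cone structure on a space of graphs in the cone complex of $X$. We instead attach to each curve a vector $\tau\in\RR^N$ that varies piecewise linearly in families. It determines a hyperplane arrangement, and the curve lives on the expansion defined by that arrangement. The moduli space is then cut out of an ordinary relative Hilbert stack by one condition: the vector of the curve equals the vector used to build the expansion.

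Some coordinates of $\tau$ are coefficients of tropical equations for plane projections of the tropical curve. These do not detect embedded points. The Euler characteristics of the components do, but they can be negative and cancel in families. We bound the negative terms and show that they occur only at points already located by the first coordinates. They can therefore be corrected to an effective zero-cycle, which supplies the remaining coordinates.

\subsection{Relation to earlier work}
Kennedy-Hunt \cite{KH} constructed logarithmic Quot spaces of simple normal crossings pairs, for supports of any dimension. Kennedy-Hunt and Ranganathan \cite{KR} proved them bounded. Our moduli problem follows \cite{KH} in identifying a subscheme with its pullbacks. That paper also compares the spaces attached to a pair and to a modification of it, and notes that a toric embedding extends the construction to schemes with a strict flat map to a smooth Artin fan. Orbifolds relative to a smooth divisor were treated by Zhou \cite{Zho}.

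Several of our tools are borrowed. The reduction to a globally generated characteristic sheaf comes from \cite{ACMW}, and the use of plane projections from Nishinou--Siebert \cite{NS}. Coefficients of tropical polynomials parameterize expansions of toric surfaces in \cite{KH21}. Decoration by Euler characteristics is central to \cite{KR}, and their positivity on components that are not tubes underlies boundedness in \cite{LW,MR}. Limits are found by Tevelev's method \cite{Tev}.

We treat only ideal sheaves of dimension at most one, and do not prove a gluing formula.

\subsection*{Outline of paper}
Section~\ref{sec:problem} defines the moduli problem. Section~\ref{sec:trop} attaches a decorated graph to a curve, and Section~\ref{sec:coords} constructs $\tau$. Section~\ref{sec:moduli} builds the model and Section~\ref{sec:dt} its virtual class. Section~\ref{sec:limits} completes the valuative criterion.

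\subsection*{Background and conventions}
Logarithmic structures and their fibre products are fine and saturated, and bases of families are noetherian algebraic stacks. The cone at a geometric point $s$ is $\sigma_s=\operatorname{Hom}(\Mb_s,\RR_{\ge0})$, and $\mathsf A_\sigma$ is the Artin cone of $\sigma$. A section $\psi$ of $\Mb^\gp$ gives a line bundle $\cO(\psi)$, which has a canonical section when $\psi\in\Mb$. Saturated morphisms are integral, and their base changes are computed on underlying stacks \cite{Tsu}. A \emph{trait} is the spectrum of a complete discrete valuation ring with algebraically closed residue field.

Fix a relatively ample bundle $H$ on the coarse space of $X$. Fix a vector bundle $\mathcal E$ on $X$ whose fibres contain every irreducible representation of the stabilizers, and a common multiple $\ell$ of the orders of the stabilizers. For schemes take $\mathcal E=\cO$ and $\ell=1$. On stacks representable over $X$, we write $\chi(\mathcal F)$ for the Euler characteristic of $\mathcal F\otimes\mathcal E^\vee$, and call $L$ ample if $L^\ell$ is ample on the coarse space. For $Z$ proper of dimension at most one, put
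\[
\chi(Z)=\chi(\cO_Z),\qquad \deg(L|Z)=\chi(L^\ell|_Z)-\chi(Z).
\]
The degree is additive in $L$, and $\chi$ is positive on nonzero sheaves with finite support. The \emph{invariants} of $Z$ are $d=\deg(H|Z)$ and $n=\chi(Z)$.

By Olsson--Starr \cite{OS}, pushing $\cO_Z\otimes\mathcal E^\vee$ forward to the coarse space embeds the Hilbert functor as a closed subscheme of a Quot scheme. In a fixed projective family, $\chi(Z)$ is therefore bounded below in terms of an ample degree of $Z$. Indeed, a quotient of $\cO(-a)^k$ is filtered by twisted structure sheaves, and a projective curve of degree $\delta$ has Euler characteristic at least $\delta(3-\delta)/2$.

\section{Alterations and transverse families}\label{sec:problem}

\subsection{Alterations}
A \emph{modification} is a finite composite of logarithmic blowups in coherent fractional ideals. Locally on its target, it is pulled back from a subdivision of a cone \cite[\S4]{Niz}. An \emph{alteration} is a finite composite of such blowups and base changes of root stacks $S^{1/k}\to S$. Alterations are proper, logarithmically \'etale monomorphisms of logarithmic stacks. They are surjective with connected fibres, and stable under base change. If an alteration $S''$ of $S$ factors through another one $S'$, we say that it \emph{dominates} $S'$. In that case $S''=S''\times_SS'$ is an alteration of $S'$.

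For a finite set $\Phi\subset\Gamma(S,\Mb^\gp)$, let $S[\Phi]$ be the universal modification on which each element of $\Phi$ has a sign, meaning that it lies locally in $\Mb$ or in $-\Mb$.

\begin{lemma}\label{lem:alt}
\begin{enumerate}[(a)]
\item After a sequence of blowups in ideals of $\Mb$, the sheaf $\Mb_S$ is generated by finitely many global sections.
\item Suppose a group $\Lambda$ of global sections generates $\Mb_U^\gp$. Then every modification of $U$ is dominated by some $U[\Phi]$ with $\Phi\subset\Lambda$, and every alteration by some $U[\Phi]^{1/k}$. In particular, for any strict map $U\to S$, every alteration of $U$ is dominated by the pullback of an alteration of $S$.
\item A morphism $Y\to S$ of finite type becomes saturated after an alteration of $S$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) This is the construction of \cite{ACMW}, which is combinatorial. Only finitely many cones occur. Subdivide barycentrically, and colour each ray by the dimension of the cone whose barycentre it spans. Every cone is now simplicial, with rays of distinct colours. Run the usual toric resolution algorithm, performing each stellar subdivision wherever the relevant coloured cone occurs as a face, and giving the new ray a new colour. Each step commutes with passage to faces. It is the blowup of the ideal defined by a function that is positive on the new rays and zero on the old ones. At the end all cones are smooth, and the functions dual to the colours generate.

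(b) A fractional ideal becomes principal once the differences of its local generators have signs. A base change of a $k$-th root stack is dominated by the $k$-th root stack. The first claim follows by induction, since $\frac1k\Lambda$ generates on $U[\Phi]^{1/k}$. For the second, apply (a) to $S$ first.

(c) Locally on $S$ there are finitely many charts $\sigma'\to\sigma$. Subdivide $\sigma$ so that the image of each face of each $\sigma'$ is a union of cones, and pass to a sufficiently divisible sublattice. Cones then map onto cones and lattice points onto lattice points, so the morphism is saturated \cite{AK,Mol}. Globalize by applying (b) to a smooth cover.
\end{proof}

\subsection{Transversality}

\begin{definition}
An \emph{expansion} of $X$ over $S\to B$ is a modification $Y\to X_S$ that is saturated over $S$. A \emph{transverse family} is a strict closed substack $Z\subset Y$ that is logarithmically flat over $S$, with fibres of dimension at most one.
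\end{definition}

Near a point $y$ over $s$ there is a strict map from $Y$ to $\cW=S\times_{\mathsf A_{\sigma_s}}\mathsf A_{\sigma_y}$. The stack $\cW$ is flat over $S$, with reduced fibres of pure dimension zero. Logarithmic flatness and smoothness over $S$ mean flatness and smoothness over $\cW$ \cite{Ols}. So transverse families are flat. By the fibrewise flatness criterion, they form an open substack of $\Hilb(Y/S)$.

\begin{lemma}\label{lem:refine}
Let $p\colon Y'\to Y$ be a morphism of expansions over $S$.
\begin{enumerate}[(a)]
\item If $Z\subset Y$ is logarithmically flat over $S$, so is $Z'=p^{-1}Z$. It has the same fibre dimension, and $Rp_\star\cO_{Z'}=\cO_Z$.
\item Let $Z'\subset Y'$ be a transverse family whose fibre at $s$ is the preimage of a transverse $Z_s\subset Y_s$. Then near $s$ it is the preimage of a unique transverse family.
\end{enumerate}
\end{lemma}

\begin{proof}
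Locally $p$ is pulled back from a subdivision $q\colon\mathsf A_\Sigma\to\mathsf A_{\sigma_y}$, and $Rq_\star\cO=\cO$. Both stacks are flat over $\mathsf A_{\sigma_s}$, so this identity survives base change to $\cW$. It then survives the flat base change $Z\to\cW$. The fibre dimension of $Z$ is its relative dimension over $\cW$, which base change preserves. This proves (a).

In (b), the derived fibre of $Rp_\star\cO_{Z'}$ at $s$ is $\cO_{Z_s}$. Near $s$ this complex is therefore an $S$-flat quotient $\cO_Z$ of $\cO_Y$, and $Z$ is transverse. The inclusion $Z'\subset p^{-1}Z$ of flat families is an equality at $s$, hence near $s$. Uniqueness follows from (a).
\end{proof}

\subsection{Models}
Let $\sH_{d,n}(S)$ be the set of transverse families with invariants $(d,n)$ on expansions over alterations of $S$, modulo pullback. It is a filtered colimit by Lemma~\ref{lem:alt}(c), and the invariants are well defined by Lemma~\ref{lem:refine}.

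\begin{definition}\label{def:model}
A \emph{model} is a logarithmic stack $\sM$, proper over $B$, with two properties.
\begin{enumerate}[(M1)]
\item There is a stack $\fB$ of finite type over $B$, \'etale and representable over $\Log_B$, and an expansion $Y$ over $\fB$, such that $\sM$ is open in the locus of transverse families with invariants $(d,n)$ in $\Hilb(Y/\fB)$. The logarithmic structure is pulled back from $\fB$.
\item For every $S\to B$, logarithmic $B$-morphisms $S\to\sM$ have no nontrivial automorphisms, and the map
\[
\varinjlim_{S'\to S}\operatorname{Hom}_B(S',\sM)\longrightarrow\sH_{d,n}(S)
\]
is bijective. The colimit is over alterations.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:models}
Base changes and alterations of models are models. Any two models have a common alteration on which their families are equivalent. A model for a modification of $X$, or for the base change of $X$ to a modification of $B$, is a model for $X$, provided $H$ and $\mathcal E$ are pulled back.
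\end{lemma}

\begin{proof}
Base change is clear. An alteration of $\sM$ satisfies (M2). It is open in $\Log_\sM=\sM\times_\fB\Log_\fB$, so it satisfies (M1) over an open substack of $\Log_\fB$. The last assertion holds because the expansions in question are cofinal.

Given two models, (M2) provides maps $g_1\colon\sM_1'\to\sM_2$ and $g_2\colon\sM_2'\to\sM_1$ from alterations. It also provides further alterations $\sM_1''$ and $\sM_2''$ on which $g_2g_1$ and $g_1g_2$ are defined and equal to the projections. Viewing alterations as subfunctors, $g_1$ and $g_2$ restrict to inverse isomorphisms between $\sM_1''\cap g_1^{-1}\sM_2''$ and $\sM_2''\cap g_2^{-1}\sM_1''$.
\end{proof}

\section{Tropicalization inside a toric bundle}\label{sec:trop}

\subsection{Embedding the target}
Apply Lemma~\ref{lem:alt}(a) to $B$ and then to $X$. By Lemma~\ref{lem:models}, we may assume that $\Mb_B$ is globally generated and that sections $f_1,\dots,f_r$ generate $\Mb_X$, with $r\ge2$. The bundle $H$ need no longer be ample. We take $f_1$ to be a suitable nonnegative combination of the exceptional sections of the blowups, so that
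\[
A=H^\kappa(-f_1)
\]
is ample over $B$ for some $\kappa>0$. Put $L_i=\cO(f_i)$, and fix $c>0$ such that all $A^c\otimes L_i^{\pm1}$ are ample.

Let $Q$ be the underlying stack of $X$, with the logarithmic structure pulled back from $B$. Let $P\to Q$ be the fibre product of the bundles $\PP(\cO\oplus L_i)$, with its toric boundary added to the logarithmic structure. Its interior $P^\circ$ is a torsor over $Q$ under $T=\Gm^r$. Let $x_i\in\Gamma(P,\Mb^\gp)$ be the $i$-th zero section minus the $i$-th infinity section, so that $\cO(x_i)=L_i$.

The canonical sections of the $L_i$ define a logarithmic map $X\to P$ under which $x_i$ pulls back to $f_i$. It is a monomorphism, because $M_X^\gp$ is generated by units and local lifts of the $f_i$.

\subsection{Standard expansions}
The $f_i$ and the generators of $\Mb_B$ embed every cone of $X$ in a fixed vector space, and finitely many cones arise. Choose a finite set $\Phi_0\subset\ZZ^r\oplus\Gamma(B,\Mb^\gp)$, containing the coordinates $x_i$, such that each of these cones is defined by sign conditions on elements of $\Phi_0$.

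For $S\to B$ and a finite set $\Phi\subset\ZZ^r\oplus\Gamma(S,\Mb^\gp)$ containing $\Phi_0$, put
\[
P_\Phi=P_S[\Phi],\qquad\cW_\Phi=\bigl(S\times[\PP^1/\Gm]^r\bigr)[\Phi].
\]
There is a strict map $P_\Phi\to\cW_\Phi$. We call $X_S[\Phi]$ a \emph{standard expansion} if $\cW_\Phi\to S$ is saturated.

\begin{lemma}\label{lem:standard}
The map $X_S[\Phi]\to P_\Phi$ is a strict closed immersion. Standard expansions are expansions, and are cofinal in the definition of $\sH_{d,n}(S)$.
\end{lemma}

\begin{proof}
A cone of $X_S$ is a fibre product of cones of $X$ and $S$ over a cone of $B$. It embeds in $\RR^r\times\sigma_s$ with the induced lattice, and is defined there by sign conditions on $\Phi_0$. So each cone of $X_S[\Phi]$ is a cone of the arrangement $\Phi$, and the map is strict. A strict proper monomorphism is a closed immersion. Cofinality follows by applying the three parts of Lemma~\ref{lem:alt} in turn to $S$, to $X_S$ and to $\cW_\Phi\to S$.
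\end{proof}

Fix a standard expansion, a geometric point $s$, and $u$ in the interior of $\sigma_s$. Evaluation at $u$ turns $\Phi$ into an arrangement $\Phi(u)$ of affine hyperplanes in $\RR^r$. Its cells index the closed strata of the fibre of $P_\Phi$, which are toric bundles over $Q_s$. We write $P_v$ and $P_e$ for the strata of a vertex and of an edge. Unbounded edges are called \emph{rays}.

A cell of dimension $k$ gives a point of codimension $k$ in the fibre of $\cW_\Phi$. Near the point of a ray, $\cW_\Phi$ is $[\mathbb A^1_S/\Gm]$. Near the point of a bounded edge it is
\begin{equation}\label{eq:node}
[\{\xi_1\xi_2=\lambda\}/\Gm],
\end{equation}
where $\lambda\in\cO_S$ is the function attached to the length of the edge.

We use Ferrand's gluing theorem \cite[Th\'eor\`eme~2.2]{Fer}. For surjections of rings $R_1\to R_0\leftarrow R_2$, a flat module over $R_1\times_{R_0}R_2$ is the same as a pair of flat modules over $R_1$ and $R_2$ with an isomorphism over $R_0$.

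\subsection{The graph of a curve}
Let $Z$ be the fibre at $s$ of a transverse family. By flatness it misses the strata of cells of dimension at least two. By gluing, it is equivalent to a collection of substacks $Z_v\subset P_v$ that miss those strata and meet each $P_e$ in a Cartier divisor $Z_e$ of $Z_v$, the same from both ends of $e$.

Let $\Gamma$ be the graph of cells whose strata meet $Z$. It lies in $\RR^r_{\ge0}$, because $x_i$ restricts to $f_i\in\Mb_X$. Decorate it by
\[
w_e=\deg(\cO(P_e)|Z_v),\qquad d_v=\deg(A|Z_v),\qquad\nu_v=2\chi(Z_v)-\sum_{e\ni v}\chi(Z_e).
\]
If $N_e$ is the normal bundle of $P_e$ in $P_v$, then $w_e=\sum_{j=1}^\ell\chi(N_e^j|_{Z_e})$. The other end of $e$ has the dual normal bundle, and $N_e^\ell$ is trivial on $Z_e$. So $w_e$ does not depend on the end, and $w_e\ge\chi(Z_e)>0$.

Let $\psi$ be an integral piecewise linear function on the arrangement, with outgoing slope $\partial_e\psi$ along $e$. Near $Z_v$ we have $\cO(\psi)=\cO(\sum\partial_e\psi\cdot P_e)$. Hence
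\begin{equation}\label{eq:balance}
\deg(\cO(\psi)|Z_v)=\sum_{e\ni v}w_e\,\partial_e\psi,\qquad
\deg(\cO(\psi)|Z)=\sum_{\text{rays }e}w_e\,\partial_e\psi.
\end{equation}
Take $\psi=x_i$. Rays have nonnegative primitive directions $\vec e$, so $\deg(L_i|Z)\ge0$. Also $|\deg(L_i|Z_v)|\le cd_v$. It follows that
\begin{equation}\label{eq:bound}
\sum_vd_v=\kappa d-\deg(L_1|Z)\le\kappa d,\qquad
\sum_{\text{rays }e}w_e\|\vec e\,\|_1=\sum_i\deg(L_i|Z)\le rc\kappa d.
\end{equation}

At each vertex $v$ and for each $i$, attach two rays parallel to the $i$-th axis. The one in the positive direction has weight $cd_v$, and the one in the negative direction has weight $cd_v+\deg(L_i|Z_v)$. Omit rays of weight zero. By \eqref{eq:balance}, the result $\widehat\Gamma$ is a balanced tropical curve with positive weights. Call $v$ a \emph{corner} if two non-parallel edges of $\widehat\Gamma$ start at $v$. Since $r\ge2$, every vertex with $d_v>0$ is a corner.

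\subsection{Tubes}
Suppose $v$ has exactly two edges $e,e'$ in $\Gamma$, pointing in opposite directions. The open strata of $v,e,e'$ form a $\PP^1$-bundle $q$ over the quotient $F$ of $P_s^\circ$ by the subgroup $\Gm$ with cocharacter $\vec e$. The strata of $e$ and $e'$ are sections. We call $v$ a \emph{tube} if $Z_v=q^{-1}(Z_e)$. A tube has $d_v=\nu_v=0$ and is not a corner.

\begin{lemma}\label{lem:tube}
If $v$ is not a corner then $\nu_v\ge0$, with equality exactly when $v$ is a tube.
\end{lemma}

\begin{proof}
Since $d_v=0$, the image of $Z_v$ in $Q$ is finite. If $v$ has no edges, then $Z_v$ is proper and lies in $P^\circ$, which is affine over $Q$. It is therefore finite, and $\nu_v>0$.

Otherwise, balancing shows that $v$ has two opposite edges. The image of $Z_v$ in $F$ is finite, since $F$ is affine over $Q$. The sheaf $\mathcal G=\cO_{Z_v}(-P_e)$ is a quotient of a line bundle of fibre degree $-1$, so $R^1q_\star\mathcal G=0$. Thus
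\[
\chi(Z_v)-\chi(Z_e)=\chi(q_\star\mathcal G)\ge0.
\]
Adding the same inequality for $e'$ gives $\nu_v\ge0$. If equality holds, then $q_\star\cO_{Z_v}=\cO_{Z_e}$, so $Z_v\subset q^{-1}(Z_e)$. The ideal of this inclusion restricts to zero on $P_e$, by transversality, so it has finite support. It vanishes because $q^{-1}(Z_e)$ has no embedded points.
\end{proof}

\subsection{Specialization}
The position $v(u)$ of a vertex is linear in $u$. For every $u\in\sigma_s$, including boundary points, we obtain a balanced one-cycle $\widehat\Gamma(u)$, taken up to subdivision, and a zero-cycle
\[
\nu(u)=\sum_v\nu_v\,[v(u)].
\]

\begin{lemma}\label{lem:special}
These two cycles are unchanged by enlarging $\Phi$, and commute with base change. If $\eta$ is a generization of $s$, the cycles of $\eta$ are the restrictions of those of $s$ to the face $\sigma_\eta$.
\end{lemma}

\begin{proof}
Base change does not affect the underlying geometric fibres. Enlarging $\Phi$ subdivides edges and inserts chains of $\PP^1$-bundles, and the new vertices are tubes.

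For generization, let $S$ be a trait. In \eqref{eq:node}, $\lambda$ is nonzero exactly when the edge is contracted on $\sigma_\eta$. Let $\bar v$ be a vertex over $\eta$, and take the preimage in $Z$ of the closure of its component of $\cW_\Phi$. This is flat over $S$. Its special fibre is the union of the $Z_v$ with $v$ restricting to $\bar v$, glued along the contracted edges. In the same way, an edge $\bar e$ gives a flat family whose special fibre is the disjoint union of the $Z_e$ with $e$ restricting to $\bar e$. By constancy of Euler characteristics, each of $d_{\bar v}$, $\deg(L_i|Z_{\bar v})$, $\nu_{\bar v}$ and $w_{\bar e}$ is the sum of the corresponding numbers over $s$.
\end{proof}

\section{Coordinates for tropical curves}\label{sec:coords}

In this section, constants depend only on the target, the choices already made, and $(d,n)$.

\subsection{Plane projections}
For $i<j$, push $\widehat\Gamma(u)$ forward to the $(x_i,x_j)$-plane. A balanced plane curve with positive weights is the corner locus of a convex piecewise linear function $h$ with integer slopes, unique up to an affine function \cite[\S3.3]{MS}. Its Newton polygon $\Delta$ is determined up to translation by the rays, so is independent of $u$. Normalize $h$ so that $h(0)=0$ and $\Delta$ lies in the positive quadrant and touches both axes. By \eqref{eq:bound}, $\Delta\subset[0,\rho]^2$ for a constant $\rho$. For each lattice point $m$ of this square, put
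\[
\alpha^{ij}_m(u)=\inf_{x\in\RR^2}\bigl(h(x)-\langle m,x\rangle\bigr)\ \text{ if }m\in\Delta,\qquad\alpha^{ij}_m(u)=0\ \text{ otherwise}.
\]
Let $\alpha(u)$ be the vector of all these numbers.

\begin{lemma}
The map $\alpha$ is continuous and rational piecewise linear on $\sigma_s$.
\end{lemma}

\begin{proof}
Subdivide $\sigma_s$ so that the projected graph has constant combinatorial type in the interior of each maximal cone. There, crossing an edge changes the affine expression for $h$ by a multiple of the equation of that edge. So
\[
h(x)=\max_m\bigl(\langle m,x\rangle+\gamma_m(u)\bigr)-\max_m\gamma_m(u),
\]
where the $\gamma_m$ are linear and $m$ runs over a fixed set with convex hull $\Delta$. The distributional Hessian of the right side is continuous in $u$. So is the Hessian prescribed by the curve, which is a sum of weighted length measures on its edges. The formula therefore persists on the closed cone. The $\alpha^{ij}_m$ are the values of the concave envelope of the numbers $\gamma_m-\max\gamma$, and these are continuous and piecewise linear.
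\end{proof}

Let $\Phi_1$ consist of the coordinates $x_i$ and the linear forms in $(x,\alpha)$
\[
\langle m-m',(x_i,x_j)\rangle+\alpha^{ij}_m-\alpha^{ij}_{m'},\qquad m\ne m'\in[0,\rho]^2\cap\ZZ^2.
\]
Solving each independent system of $r$ of these for $x$ gives finitely many rational linear maps $p_1,\dots,p_k$. Every vertex of the arrangement $\Phi_1(\alpha)$ is one of the points $p_j(\alpha)$.

\begin{lemma}\label{lem:corners}
Let $u$ be interior to $\sigma_s$. Every edge of $\widehat\Gamma$ lies in the one-skeleton of $\Phi_1(\alpha(u))$, and every corner is one of the $p_j(\alpha(u))$. There is a constant $C>0$ with $\nu_v>-C$ for all $v$.
\end{lemma}

\begin{proof}
Let $e$ be an edge on which $x_i$ is not constant. For each $j\ne i$, its projection lies in the corresponding plane curve, since positive weights cannot cancel. So the preimage of the line spanned by that projection is a hyperplane of the arrangement. These $r-1$ hyperplanes cut out the line spanned by $e$. A corner lies on two non-parallel such lines, so it is a vertex of the arrangement.

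The same projections give $w_e\le\rho$. Moreover $\vec e$ spans a ray of the fixed fan $\Phi_1(0)$. Hence $v$ has boundedly many edges, and $Z_v$ is a closed substack of a fibre of the fixed projective toric bundle over $Q$ with that fan. This bundle has an ample line bundle of the form $A^a(\psi)$. By \eqref{eq:balance} and \eqref{eq:bound}, its degree on $Z_v$ is bounded. So $\chi(Z_v)$ is bounded below, while $\chi(Z_e)\le w_e\le\rho$.
\end{proof}

\subsection{The remaining vertices}
Enlarge $C$ so that $J=2n+Ck$ is positive. We have $2n-\deg\nu(u)=\sum_{\text{rays}}\chi(Z_e)\ge0$. Consider the zero-cycle of degree $J$
\[
\zeta(u)=\nu(u)+C\sum_{j=1}^k[p_j(\alpha(u))]+\bigl(2n-\deg\nu(u)\bigr)[0].
\]
For interior $u$, Lemmas~\ref{lem:tube} and~\ref{lem:corners} show that $\zeta(u)$ is effective, and that its support contains every vertex that is not a tube.

On a maximal cone where $\alpha$ is linear, $\zeta$ is an integer combination of linear maps to $\RR^r$. Evaluating at a general point shows that each distinct map has a nonnegative coefficient. So $\zeta(u)$ is effective on all of $\sigma_s$. List the $i$-th coordinates of its points in increasing order as $y_{i1}(u)\le\dots\le y_{iJ}(u)$. These functions are continuous and rational piecewise linear. Define
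\[
\tau=(\alpha,y)\colon\sigma_s\to\RR^N,\qquad\Phi_2=\Phi_1\cup\{x_i-y_{ij}\}\subset\ZZ^r\oplus\ZZ^N.
\]
The number $N$ and the set $\Phi_2$ do not depend on the family.

\begin{proposition}\label{prop:tau}
Let $Z$ be a transverse family with invariants $(d,n)$ on a standard expansion over $S$.
\begin{enumerate}[(a)]
\item The maps $\tau$ are unchanged by enlarging $\Phi$, and commute with base change and generization.
\item For interior $u$, the graph $\Gamma$ lies in the one-skeleton of the arrangement $\Phi_2(\tau(u))$. Each of its vertices is a tube or a vertex of that arrangement.
\item After an alteration of $S$, the maps $\tau$ are given by an element $\tau(Z)\in\Gamma(S,\Mb^\gp)^N$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (a) is Lemma~\ref{lem:special}. In (b), the edges are handled by Lemma~\ref{lem:corners}. A vertex that is not a tube lies in the support of $\zeta(u)$, so for every $i$ its $i$-th coordinate is some $y_{ij}(u)$.

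For (c), take a smooth neighbourhood of $s$ with a chart by $\Mb_s$. Shrink it so that every irreducible component of every stratum has $s$ in its closure. By (a), applied to the generic points of these components, all the maps $\tau$ on this neighbourhood are restrictions of the one at $s$. That map becomes linear after a subdivision and integral after a root construction. Now apply Lemma~\ref{lem:alt}(b) to a finite cover by such neighbourhoods.
\end{proof}

\section{Moduli of ideal sheaves}\label{sec:moduli}

\subsection{Construction and boundedness}
The stack $\fB_0=B\times[\PP^1/\Gm]^N$ represents $N$-tuples of sections of $\Mb^\gp$ that have signs. Let $z$ be the universal tuple, and put $\Phi=\Phi_0\cup\Phi_2(z)$. By Lemma~\ref{lem:alt}(c), there is an alteration $\fB_1\to\fB_0$ over which $\Phi$ defines a standard expansion $Y$. Let $\mathcal H\subset\Hilb(Y/\fB_1)$ be the open substack of transverse families with invariants $(d,n)$.

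\begin{lemma}
The stack $\mathcal H$ is of finite type over $B$.
\end{lemma}

\begin{proof}
The function $\psi=\sum_{\varphi\in\Phi}\max(\varphi,0)$ is strictly convex on the arrangement. So $A^a(\psi)$ is ample over $\fB_1$ for large $a$. By \eqref{eq:balance} and \eqref{eq:bound}, its degree on $Z$ is bounded. Since $\chi(Z)=n$, finitely many Hilbert polynomials occur.
\end{proof}

By Proposition~\ref{prop:tau}(c) and Lemma~\ref{lem:alt}(b), there is an alteration $\fB\to\fB_1$ such that, on $\mathcal H\times_{\fB_1}\fB$, the coordinates of $\tau(Z)-z$ are sections of $\Mb^\gp$ with signs. Define
\[
\sM=\DT_{d,n}(X/B)\subset\mathcal H\times_{\fB_1}\fB
\]
to be the open locus where they vanish. It satisfies (M1).

A section with a sign vanishes at a point if and only if its pullback along a logarithmic map vanishes at a preimage. So a logarithmic map $S\to\sM$ consists of a map $S\to\fB$ and a transverse family $Z\subset Y_S$ with invariants $(d,n)$, subject to
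\begin{equation}\label{eq:stable}
\tau(Z)=z.
\end{equation}
Such maps have no automorphisms, because $\fB\to\fB_0$ is a monomorphism.

\subsection{The universal property}

\begin{proposition}\label{prop:universal}
The stack $\sM$ satisfies (M2).
\end{proposition}

\begin{proof}
Suppose two maps $S\to\sM$ give equivalent families. After an alteration, the families agree on a common standard refinement. By Proposition~\ref{prop:tau}(a) and \eqref{eq:stable}, the two tuples $z$ agree. So the maps to $\fB$ agree, and both families lie in the same $Y_S$. They are equal by Lemma~\ref{lem:refine}(a).

For surjectivity, take a family $Z'$ on a standard expansion $X_S[\Phi']$. After an alteration, $\tau(Z')$ defines a map $S\to\fB$. After enlarging $\Phi'$ and altering again, $\Phi'$ contains the pullback of $\Phi$. We must show that $Z'$ is pulled back from $Y_S$. By Lemma~\ref{lem:refine}(b), we may check this at a geometric point.

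By Proposition~\ref{prop:tau}(b), a vertex of the graph of $Z'$ that is not a vertex of $\Phi(u)$ is a tube in the interior of an edge of $\Phi(u)$. The support of the graph is therefore a union of closed cells of $\Phi(u)$. Over each of these edges, $P_{\Phi'}\to P_\Phi$ inserts a chain of $\PP^1$-bundles, and on that chain $Z'$ is the preimage of a single finite substack. So the $Z'_v$, for $v$ a vertex of $\Phi(u)$, glue to a transverse substack of $P_\Phi$ with preimage $Z'$. It is the schematic image of $Z'$, so it lies in $Y$.
\end{proof}

\subsection{Properness}

\begin{theorem}
The stack $\sM$ is proper over $B$, with finite diagonalizable stabilizers.
\end{theorem}

\begin{proof}
It is of finite type with affine diagonal, so we use the valuative criteria. Let $\spec R$ be a trait with fraction field $K$.

\smallskip\noindent\textsc{Step I. Existence of limits.}
Take a $K$-point of $\sM$ whose image in $B$ extends to $R$. After a finite extension, it underlies a map from a standard logarithmic point $\eta$. Proposition~\ref{prop:limit} below extends the family, up to equivalence and a further extension, over a logarithmic trait $S$. By (M2), there is an alteration $S'\to S$ and a map $S'\to\sM$ that agrees with the given map on an alteration of $\eta$. That alteration has a point over a finite extension of $K$. The point extends to a trait in $S'$, because $S'\to S$ is proper.

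\smallskip\noindent\textsc{Step II. A common logarithmic structure.}
Let $g_1,g_2\colon\spec R\to\sM$ be maps of underlying stacks over $B$, identified over $K$. Let $M_\eta$ be the common logarithmic structure on $\spec K$. Both pulled back structures on $\spec R$ have global charts. Let $\Lambda\subset\Gamma(M_\eta^\gp)$ be the finitely generated group they span. Take the saturated submonoid of $\Lambda$ generated by the two charts and by $\Lambda\cap(R\smallsetminus0)$.

This monoid is a chart for a logarithmic structure on $S=\spec R$. Its generic fibre is $M_\eta$, and its sections inject into those of $M_\eta$. Both $g_i$ become logarithmic maps from $S$, and by this injectivity they induce the same map to $B$.

\smallskip\noindent\textsc{Step III. Uniqueness of limits.}
The two expansions have a common standard refinement over an alteration of $S$. Pull back to a trait $S''$ that maps to this alteration and is finite over $S$. The two families are flat over $S''$ and agree generically, so they agree. By \eqref{eq:stable}, $g_1^\star z-g_2^\star z$ vanishes on $S''$.

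This difference also vanishes at $\eta$, so its coordinates are represented by elements of $K^\times$. They are units on $S''$, hence units in $R$. Thus $g_1^\star z=g_2^\star z$ on $S$. The maps to $\fB$ therefore agree, and so do the families, by flatness. The resulting isomorphism extends the given one, since logarithmic maps $\eta\to\sM$ have no automorphisms.

\smallskip\noindent\textsc{Step IV. Stabilizers.}
The stabilizer of a geometric point acts faithfully on its logarithmic structure. It acts trivially on $\Mb^\gp$, which is rationally generated by global sections. So it is a subgroup of the torus $\operatorname{Hom}(\Mb^\gp,\Gm)$. It is proper by separatedness, hence finite.
\end{proof}

With Lemma~\ref{lem:models}, this proves the first paragraph of Theorem~A.

\section{Donaldson--Thomas theory}\label{sec:dt}

In this section $X\to B$ is logarithmically smooth of relative dimension three.

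\subsection{The obstruction theory}
Let $\sM$ be a model with universal expansion $\pi\colon Y\to\sM$ and universal ideal sheaf $\cI$. The following completes Theorem~A.

\begin{proposition}\label{prop:pot}
The complex $(R\pi_\star R\mathcal Hom(\cI,\cI)_0)^\vee[-1]$ is a perfect obstruction theory for $\sM\to\fB$, and hence for $\sM\to\Log_B$. It is unchanged by refining $Y$. If $X$ is a scheme, its rank at $Z$ is
\[
\deg(T^{\log}_{X/B}|Z)+\sum_{\mathrm{rays}\ e}w_e.
\]
\end{proposition}

\begin{proof}
The map $\pi$ is proper, tame and flat. Its fibres are Cohen--Macaulay \cite[II.4.1]{Tsu} and of pure dimension three. Locally $Y$ is smooth over $\cW$ and $Z$ is flat over $\cW$, so $\cO_Z$ and $\cI$ are perfect. Since $\cI$ has rank one, the trace splits $\cO\to R\mathcal Hom(\cI,\cI)$ in every characteristic.

Let $\mathcal P\to\fB$ be the derived stack of rank one perfect complexes on the expansion with trivialized determinant. Its tangent complex at $\cI$ is $R\pi_\star R\mathcal Hom(\cI,\cI)_0[1]$. See \cite[\S5.1]{HLP} for mapping stacks, and \cite{STV,LO} for the determinant and the trace.

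Since $Z$ has codimension at least two in Cohen--Macaulay fibres, functions extend uniquely across it, also after base change. So $\det\cI$ is canonically trivial, and we obtain a map $\sM\to\mathcal P$. A deformation of $\cI$ over a square-zero thickening is a flat sheaf $\cI'$ that is invertible away from $Z$. A trivialization of its determinant identifies it with $\cO$ there. This identification extends uniquely to a map $\cI'\to\cO$ that lifts the inclusion, and is therefore injective with flat cokernel. Thus $\sM\to\mathcal P$ is formally \'etale on classical test schemes. By \cite[Theorem~4.5]{BF}, it defines an obstruction theory.

On a geometric fibre, $\mathcal Hom(\cI,\cI)=\cO$. By the Auslander--Buchsbaum formula, $\cI$ has projective dimension at most two, and at most one away from the finitely many closed associated points of $Z$. So the traceless complex has only two cohomology sheaves. These are $\mathcal Ext^1$, supported on $Z$, and $\mathcal Ext^2$, with finite support. Its hypercohomology lies in degrees one and two, so the obstruction theory is perfect.

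Let $p\colon Y'\to Y$ be a refinement. Flatness over $\cW$ shows that $Lp^\star\cI$ is the ideal of $p^{-1}Z$. Also $Rp_\star\cO=\cO$, by Lemma~\ref{lem:refine}(a). By the projection formula, pullback of complexes is an isomorphism on tangent complexes, so it identifies the obstruction theories.

Finally let $X$ be a scheme, and let $\omega$ be the dualizing sheaf of a fibre, which is invertible near $Z$. Write $\chi(-,-)$ for the Euler pairing. Serre duality gives $\chi(\cO_Z,\cO_Z)=-\chi(\cO_Z,\omega|_Z)$. The sheaves $\cO_Z$ and $\omega|_Z$ differ by classes of points, which pair to zero with the rank zero complex $\cO_Z$. So $\chi(\cO_Z,\cO_Z)=0$, and the rank is
\[
\chi(\cO,\cO_Z)+\chi(\cO_Z,\cO)=-\deg(\omega|Z).
\]
Near $Z$, the bundle $\det\Omega^{\log}$ is $\omega$ twisted by the divisors of the rays.
\end{proof}

\subsection{Independence of the model}
We now work over $\CC$, with rational coefficients. Over a point $b$, the stack $\fB$ has pure dimension zero. Define $[\sM]^\vir$ to be the virtual pullback of its fundamental cycle.

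We use the pushforward formula \cite[Theorem~4.1]{Man}, \cite{HW}, \cite[Appendix~B]{BS} in the following form. Suppose $\fB'\to\fB$ is proper, of Deligne--Mumford type, and carries the fundamental cycle to the fundamental cycle. Then $\sM\times_\fB\fB'\to\sM$ carries the virtual class to the virtual class.

\begin{lemma}\label{lem:cycle}
This hypothesis holds for any alteration of $\fB$. It also holds for $\fB\times_bb'\to\fB$, where $b'\to b$ is the map of standard logarithmic points that extracts a $k$-th root of the generator.
\end{lemma}

\begin{proof}
If $b$ is trivial, an alteration is birational. Otherwise $\fB$ is locally the divisor $\{t=0\}$ in a toric stack over $\mathbb A^1$. An alteration is induced by a proper birational toric map, and the projection formula applies. In the second case, the toric map $g$ is finite of degree $k$ and $g^\star t=(t')^k$. So $k\,g_\star[t'=0]=k\,[t=0]$.
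\end{proof}

\begin{proof}[Proof of Theorem~B(i)]
Let $\sM'\to\sM$ be an alteration. By Lemma~\ref{lem:alt}(b), it is dominated by the pullback $\sM''$ of an alteration of $\fB$. The map $\sM''\to\sM'$ is pulled back from the induced alteration of $\Log_\fB$. So $[\sM'']^\vir$ pushes forward to both $[\sM']^\vir$ and $[\sM]^\vir$. Hence $[\sM']^\vir$ pushes forward to $[\sM]^\vir$.

The expansions of two models have a common refinement over an alteration of $\fB_1\times_b\fB_2$. On a sufficiently fine common alteration of the models, their families have the same pullback to this refinement. The two obstruction theories then agree by Proposition~\ref{prop:pot}. Finally, a model for a modification of $X$ is itself a model for $X$.
\end{proof}

\subsection{Deformation invariance}

\begin{proof}[Proof of Theorem~B(ii)]
Choose an alteration $B'\to B$ such that $\fB'=\fB\times_BB'$ is saturated over $B'$. Then $B'$ is connected, and $\fB'\to B'$ is flat of relative dimension zero. Over a smooth connected curve mapping to $B'$, we obtain a proper family of moduli spaces with a virtual class. Virtual pullback commutes with Gysin maps \cite{Man}, so this class restricts to the virtual class of each fibre. The integral of $\gamma$ is therefore the same over all closed points of $B'$.

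Suppose $b$ lifts to $B'$. By saturatedness, $\fB\times_Bb$ and $\sM\times_Bb$ are the ordinary fibres over the image point. A trivial point always lifts. A standard point lifts after extracting a root of its generator, and by Lemma~\ref{lem:cycle} this does not change the integral.
\end{proof}

\subsection{Simple normal crossings pairs}
We recall what is needed from \cite[\S\S3--4]{MR}. The space $\DT_{\beta,n}(X|D)$ is proper, and is open in a relative Hilbert stack over the Artin fan of a cone space $\mathsf T$. The points of $\mathsf T$ are graphs embedded in the cone complex of $X$, with rays parallel to the axes. A cone of maps from a fixed graph is sent piecewise linearly to $\mathsf T$ by taking images. The vertices of an image are the images of vertices and the crossing points. In our terms, the stability condition says that erasing the tubes of $\Gamma$ yields the graph named by the point of $\mathsf T$.

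\begin{proof}[Proof of Theorem~B(iii)]
Take the $f_i$ to be the components of $D$, together with zero sections. Families of class $\beta$ with rays parallel to the axes form an open and closed subfunctor of $\sH_{d,n}$. We show that an alteration of $\DT_{\beta,n}(X|D)$ is a model for it. Lemma~\ref{lem:models} and the proof of (i) then give the result.

After an alteration of the base, the expansion of \cite{MR} is refined by an open part of a standard expansion. Lemma~\ref{lem:refine} gives (M1), and the refinement argument in Proposition~\ref{prop:pot} identifies the obstruction theories.

For (M2), attach to a family and an interior point $u$ the graph $G(u)$ obtained by erasing tubes. Taking images extends $G$ to a piecewise linear map $\sigma_s\to\mathsf T$. We check that it commutes with generization. In the notation of Lemma~\ref{lem:special}, this means that $\bar v$ is a tube exactly when all vertices over it are tubes and all their edges are parallel.

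If the latter holds, then $\bar v$ is not a corner and $\nu_{\bar v}=0$, so it is a tube. Conversely, let $\bar v$ be a tube. The vertices over it have $d_v=0$. Prolonging the uncontracted edges at these vertices gives a balanced curve with parallel rays. Its projection along that direction is compact and balanced, so has no edges. Hence all the edges are parallel. By Lemma~\ref{lem:tube} the $\nu_v$ are nonnegative, and they sum to zero. So every $v$ is a tube.

Thus $G$ has the properties of $\tau$ in Proposition~\ref{prop:tau}, with the universal graph over $\mathsf T$ in place of the arrangement. Stability takes the place of \eqref{eq:stable}. The proof of Proposition~\ref{prop:universal} uses only these properties, and gives (M2).
\end{proof}

Guzman \cite{Guz} proved the following formula for simple normal crossings pairs, as conjectured in \cite{MR}.

\begin{corollary}
Let $X$ be a projective threefold, logarithmically smooth over $\CC$, and let $M(q)=\prod_{k\ge1}(1-q^k)^{-k}$. Then
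\[
\sum_n\deg[\DT_{0,n}(X)]^\vir q^n=M(-q)^{\int_Xc_3(T_X^{\log}\otimes K_X^{\log})}.
\]
\end{corollary}

\begin{proof}
Both sides are invariant under modifications, and some modification of $X$ is a pair as in \cite{MR}. In degree zero, \eqref{eq:bound} shows that the curve class vanishes and that there are no rays. So Theorem~B(iii) accounts for the whole space.
\end{proof}

\begin{remark}[Insertions]
Since $\cI$ is perfect and $\pi$ is proper and flat, descendents are defined as in \cite[\S5.4]{MR}. Evaluation maps come from (M2). Suppose the logarithmic structure of $X$ is the sum of one defined over $B$ and that of a divisor $D$. Give $D$ the first structure, take $f_1,\dots,f_{r-1}$ from it, and let $f_r$ correspond to $D$. The divisor of $P_\Phi$ in the positive $x_r$-direction is the toric bundle defined by the elements of $\Phi$ that do not involve $x_r$. A transverse family meets it in a transverse family of points on an expansion of $D$, compatibly with refinements. So a suitable model maps to $\coprod_k\DT_{0,k}(D/B)$.
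\end{remark}

\section{Transverse limits}\label{sec:limits}

Let $\spec R\to B$ be a trait with fraction field $K$ and uniformizer $\varpi$. We write $t$ for the class of $\varpi$ in a characteristic monoid.

\subsection{One component}
A fan in $\RR^r\times\RR_{\ge0}$, with coordinates $(x,t)$, defines a toric scheme $W$ over $R$ and a bundle $P_W=(W\times_RP^\circ_R)/T$. The following is Tevelev's argument \cite{Tev}, applied to a torsor.

\begin{lemma}\label{lem:tevelev}
Let $V\subset P^\circ_K$ be a closed substack. There is a finite set $\Psi$ of integral linear forms in $(x,t)$ with the following property. If they have signs on each cone of the fan, the closure of $V$ in $P_W$ is flat over $[W/T]$. The same set works after finite extensions of $K$. If $V$ is invariant under a one-parameter subgroup, the forms vanish on its direction.
\end{lemma}

\begin{proof}
Let $\overline V$ be the closure in $P_K$. The relevant part of $\Hilb(P_R/R)$ embeds equivariantly in the projective space of a sum of characters of $T$. So the orbit map $g\mapsto g^{-1}\overline V$ has coordinates $c_jg^{m_j}$ with $c_j\in K$. Let $\Psi$ consist of the forms
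\[
\langle m_j-m_k,x\rangle+\operatorname{val}(c_j/c_k)\,t,\qquad c_jc_k\ne0.
\]
The last two assertions are clear.

If the forms have signs, then on each affine chart of $W$ one coordinate divides the others. So the orbit map extends to $W$. The resulting flat family, restricted to $W\times_RP_R^\circ$, is the closure of $\{(g,p):gp\in V\}$. It is invariant under the antidiagonal action of $T$. Its quotient is the closure of $V$ in $P_W$, which is therefore flat over $[W/T]$.
\end{proof}

\subsection{Gluing the limits}

\begin{proposition}\label{prop:limit}
Let $\eta=\spec K$ be a standard logarithmic point over $B$, compatibly with $\spec R\to B$, and let $Z$ be a transverse family over $\eta$. After a finite extension of $K$ and extraction of a root of the generator of $\Mb_\eta$, the following exist: a logarithmic structure on $S=\spec R$ over $B$ with generic fibre $\eta$, and a transverse family over $S$ whose generic fibre is equivalent to $Z$.
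\end{proposition}

\begin{proof}
We may assume that $Z$ lies on a standard expansion $X_\eta[\Phi]$. Let $\epsilon$ denote the generator of $\Mb_\eta$ and also a lift of it to $M_\eta$. Let $\Gamma$ be the graph of $Z$ at $\epsilon=1$.

\smallskip\noindent\textsc{Step I. The base.}
Give $S$ the logarithmic structure freely generated by $\varpi$ and $\varpi^{-k}\epsilon$, the second mapping to zero in $R$. Its cone is $\sigma=\{\epsilon\ge kt\ge0\}$. Any finite set of sections of $M_\eta$ whose images in $K$ lie in $R$ is contained in $M_S$ for large $k$. Applying this to a chart of $B$ extends $\eta\to B$ to $S$.

\smallskip\noindent\textsc{Step II. The expansion.}
The lift $\epsilon$ identifies the open stratum of a vertex with $P_K^\circ$. It identifies the open stratum of an edge $e$ with the quotient of $P_K^\circ$ by the subgroup with cocharacter $\vec e$. For each cell $\theta$ of $\Gamma$, let $V_\theta\subset P_K^\circ$ be the preimage of the part of $Z$ in that stratum. Let $\Psi_\theta$ be the set given by Lemma~\ref{lem:tevelev}, and choose a rational point $p_\theta\in\theta$. Form $\Phi'$ from $\Phi\cup\Phi_0$ by adding integral multiples of the forms
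\[
\psi(x-\epsilon p_\theta,\,t),\qquad\psi\in\Psi_\theta.
\]
For large $k$, each cone of this arrangement in $\RR^r\times\sigma$ maps onto a face of $\sigma$. After adjoining roots of $\epsilon$ and $\varpi$, it defines a standard expansion over $S$. Let $Z'$ be the pullback of $Z$ to its generic fibre.

\smallskip\noindent\textsc{Step III. The components.}
A vertex $v$ of the graph of $Z'$ lies in the relative interior of a cell $\theta$ of $\Gamma$, and $Z'_v$ is the closure of $V_\theta$. The closure $\overline P_v$ of $P_v$ in $P_{\Phi'}$ is a bundle $P_W$. In the coordinates $(x-\epsilon v,t)$, its fan is cut out by the elements of $\Phi'$ that vanish at $(x,\epsilon,t)=(v,1,0)$. These include multiples of all elements of $\Psi_\theta$, because those forms are invariant under translation along $\theta$.

By Lemma~\ref{lem:tevelev}, the closure $\overline Z_v$ of $Z'_v$ is flat over the corresponding component of $\cW_{\Phi'}$. Its fibres have dimension at most one, so it meets only strata of vertices and edges.

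\smallskip\noindent\textsc{Step IV. The union.}
Let $\overline Z$ be the union of the $\overline Z_v$. It is flat over $\cW_{\Phi'}$ wherever that stack is locally irreducible. The only other case is \eqref{eq:node} with $\lambda=0$. There two components $\overline P_v$ and $\overline P_{v'}$ meet in the closure $\overline P_e$ of a generic stratum. By Step III, both $\overline Z_v\cap\overline P_e$ and $\overline Z_{v'}\cap\overline P_e$ are flat over $R$. Both have generic fibre $Z'_e$, so they are equal. Ferrand's theorem shows that $\overline Z$ is flat over $\cW_{\Phi'}$ here too.

In particular $\overline Z$ is flat over $R$, with generic fibre $Z'$. It therefore lies in the closed substack $X_S[\Phi']\subset P_{\Phi'}$, and is the required family.
\end{proof}

\end{document}
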